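\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\Vs}{V^{\mathrm{SBM}}_p}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{The lower tail of triangle counts in dense random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_n$ count the triangles in $G(n,p)$, with $p$ fixed. The large deviation principle of Chatterjee and Varadhan expresses the probability of $T_n\le\eta\E[T_n]$ through a nonconvex variational problem over graphons. Huang and Li recently solved the limit of this problem as $p\to0$. We solve the problem itself for every $p\le1/2$ and every $\eta\in(0,1)$, in particular for the uniform random graph $G(n,1/2)$. There is one phase transition, and it is of first order. On one side the conditioned graph is close to an Erd\H os--R\'enyi graph, and on the other it is close to a block model with two equal blocks. This determines the lower tail half of the phase diagram of Zhao for $p\le1/2$. The main step is a sharp entropic strengthening of Mantel's theorem, which is proved without a computer search.
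\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lower tails at constant edge probability}
Fix $p,\eta\in(0,1)$ and let $T_n$ be the number of triangles in $G(n,p)$. How small is $\P[T_n\le\eta\E[T_n]]$, and which graphs account for it? Chatterjee and Varadhan~\cite{CV} turned these questions, and their upper tail counterparts, into optimization problems over graphons. For the upper tail, Lubetzky and Zhao~\cite{LZ} found the exact region in which the conditioned graph is again of Erd\H os--R\'enyi type. For the lower tail, Zhao~\cite{Zha} found one region where this happens and one where it does not, with a wide gap between them. Huang and Li~\cite{HL} closed the gap in the limit $p\to0$ by a computer assisted proof, and they list the case of fixed $p$ as an open problem.

Here we answer both questions for all $p\le1/2$. For $p=1/2$ this gives the exponential growth rate of the number of graphs with few triangles, and describes a typical such graph.

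\subsection{Main results}
Let $i_p(x)=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}$. Consider the random graph with two equal blocks, edge probability $a$ within the blocks and edge probability $b$ between them. Its limit is denoted by $B_{a,b}$ and has triangle density $(a^3+3ab^2)/4$. For $0<q<p$ put
\begin{equation}\label{eq:Vs}
\Vs(q)=\min\Big\{\frac{i_p(a)+i_p(b)}2: a,b\in[0,1],\ \frac{a^3+3ab^2}4\le q^3\Big\},
\end{equation}
and let $q_*=q_*(p)=\sup\{q\in(0,p):\Vs(q)<i_p(q)\}$.

\begin{theorem}\label{thm:rate}
Fix $p\in(0,1/2]$ and $\eta\in(0,1)$, and let $q=\eta^{1/3}p$. Then
\[
-\log\P\big[T_n\le\eta\E[T_n]\big]=(1+o(1))\frac{n^2}2\times
\begin{cases}i_p(q)&\text{if }q\ge q_*,\\ \Vs(q)&\text{if }q<q_*.\end{cases}
\]
\end{theorem}

We will see that for $q\le q_*$ a single pair $(a_q,b_q)$ with $a_q<b_q$ attains \eqref{eq:Vs}. Let $W_n$ be the step graphon of $G(n,p)$, and let $\delta_\square$ be the cut distance~\cite{Lov}.

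\begin{theorem}\label{thm:structure}
Let $p,\eta,q$ be as above and let $\delta>0$. There is $c>0$ such that, for large $n$, the following has probability at least $1-e^{-cn^2}$ given $T_n\le\eta\E[T_n]$.
\begin{enumerate}[label=(\alph*)]
\item If $q>q_*$, then $\delta_\square(W_n,q)<\delta$.
\item If $q<q_*$, then $\delta_\square(W_n,B_{a_q,b_q})<\delta$.
\item If $q=q_*$, then one of these two inequalities holds.
\end{enumerate}
\end{theorem}

For $p=1/2$, solving \eqref{eq:Vs} numerically gives $q_*\approx0.1265$, that is, $\eta\approx0.0162$, with $(a_{q_*},b_{q_*})\approx(0.0147,0.428)$. As $\eta$ decreases through this value, the edge density of the conditioned graph jumps up from about $0.13$ to about $0.22$.

\subsection{The variational problem}
A \emph{kernel} is a bounded symmetric measurable function on $[0,1]^2$, and a \emph{graphon} is a kernel with values in $[0,1]$. Write
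\[
t(W)=\iiint W(\omega_1,\omega_2)W(\omega_2,\omega_3)W(\omega_1,\omega_3),\qquad I_p(W)=\iint i_p(W).
\]
The problem behind Theorems~\ref{thm:rate} and~\ref{thm:structure} is
\begin{equation}\label{eq:V}
V_p(q)=\min\{I_p(W):W\text{ a graphon},\ t(W)\le q^3\}.
\end{equation}
Kernels that agree almost everywhere are identified. A \emph{relabeling} of $B_{a,b}$ is a graphon equal to $a$ on $P^2\cup(P^c)^2$ and to $b$ elsewhere, for a set $P$ of measure $1/2$.

\subsection{Solution of the variational problem}

\begin{theorem}\label{thm:main}
Let $0<p\le1/2$. Then $0<q_*<p$, and the minimizers of \eqref{eq:V} are as follows.
\begin{enumerate}[label=(\alph*)]
\item For $q>q_*$ the only minimizer is the constant $q$.
\item For $q<q_*$ the minimizers are the relabelings of $B_{a_q,b_q}$.
\item For $q=q_*$ the minimizers are the constant $q_*$ and the relabelings of $B_{a_{q_*},b_{q_*}}$.
\end{enumerate}
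Moreover $a_q\le b_q/24$ for all $q\le q_*$, so the transition is discontinuous.
\end{theorem}

The theorem rests on an inequality that does not involve $p$. Call a nonnegative kernel $X$ with $\iint X=1$ a \emph{density}. Put
\[
h(x)=x\log x-x+1,\qquad S(X)=\iint h(X)=\iint X\log X,\qquad \phi(\ep)=\frac{h(1-\ep)+h(1+\ep)}2 .
\]
The density $B_{1-\ep,1+\ep}$ has $t=1-\ep^3$ and $S=\phi(\ep)$. Let $\ep_0=0.92$, $y_0=\ep_0^3=0.778688$ and $\kappa=\phi(\ep_0)/y_0=0.674471\ldots$, and define
\[
\Phi(y)=\kappa y\quad(0\le y\le y_0),\qquad \Phi(y)=\phi(y^{1/3})\quad(y_0\le y\le1).
\]

\begin{theorem}\label{thm:ineq}
Every density $X$ with $t(X)\le1$ satisfies $S(X)\ge\Phi(1-t(X))$.
\end{theorem}

For $t(X)=0$ this says $S(X)\ge\log2$, which is Mantel's theorem in entropic form. The bound is attained for every $t(X)\in[0,1-y_0]$. It also gives the following result on graphs with two prescribed densities.

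\begin{corollary}\label{cor:et}
Let $0<m\le1/2$ and $0<\tau\le0.221312\,m^3$, and define $\ep$ by $\tau=m^3(1-\ep^3)$. Among graphons with edge density $m$ and triangle density $\tau$, the entropy is maximized exactly by the relabelings of $B_{m(1-\ep),m(1+\ep)}$.
\end{corollary}

\subsection{Related work}
\noindent\textbf{Fixed $p$.} Zhao~\cite{Zha} proved that the constant is the unique minimizer above a curve $\overline q(p)$. By testing the graphons $B_{a,b}$, he showed that it is not a minimizer below a second curve. The two curves have slopes $0.466\ldots$ and $0.209\ldots$ at the origin. Theorem~\ref{thm:main} shows that for $p\le1/2$ the curve given by the graphons $B_{a,b}$ is the true boundary. It also confirms his suspicion that two minimizers coexist there.

\medskip\noindent\textbf{The sparse limit.} As $p\to0$, $V_p(rp)/p$ converges to the minimum of $\iint h(W)$ subject to $t(W)\le r^3$~\cite{Zha}. This limit governs the lower tail for $n^{-1/2}\ll p\ll1$ by Kozma and Samotij~\cite{KS}. Chin~\cite{Chi} proved that it has a single first order transition, Kwan and Pham~\cite{KP} solved a penalized version, and Huang and Li~\cite{HL} found all its minimizers. Letting $p\to0$ in Theorem~\ref{thm:main} gives a new proof of their formula for the minimum value.

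The dense case needs more than these results. Rescaling the theorem of~\cite{HL} gives $S\ge\phi(\ep)$ for $\ep\ge0.9607\ldots$, whereas the transition in $G(n,1/2)$ occurs at $\ep\approx0.934$. A linear penalty cannot reach this point either. Indeed, $\phi(\ep)/\ep^3$ decreases until $\ep\approx0.948$, so for smaller $\ep>0$ the density $B_{1-\ep,1+\ep}$ minimizes $S+\gamma t$ for no $\gamma$.

\medskip\noindent\textbf{Prescribed edge and triangle densities.} A phase with two equal blocks is part of the phase portrait conjectured by Kenyon, Radin, Ren and Sadun~\cite{KRRS}. It was established for $m$ near $1/2$ by Neeman, Radin and Sadun~\cite{NRS}, and for each $m<1/2$ and sufficiently small $\tau$ by Radin and Sadun~\cite{RS}. Corollary~\ref{cor:et} gives an explicit range that is uniform in $m$. Some restriction on $\tau$ is needed, since the conclusion fails for $m<(3-\sqrt3)/6$ and $\tau$ close to $m^3$~\cite{NRS}.

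\medskip\noindent\textbf{Methods.} The Euler--Lagrange equation, the estimate $\iint(X-1)^2\ge(1-t(X))^{2/3}$ and the scaling argument of Section~\ref{sec:dense} go back to~\cite{Zha}; scaling is also central in~\cite{Chi,HL}. From~\cite{HL} we take the ideas of comparing multipliers with those of the two block family and of integrating pointwise certificates against the Euler--Lagrange equation. Our certificates are functions of one variable. They are built by interpolation, as in the classical theory of moment problems~\cite{KSt}.

\subsection{Overview of the proof}
If Theorem~\ref{thm:ineq} fails, a worst counterexample satisfies $\log X=\alpha-\mu C$, where $C$ is its codegree kernel and $\mu$ is a slope of $3\Phi$ (Section~\ref{sec:EL}). We use this equation in two ways. First, it expresses the mean and variance of $\log X$ through the spectrum of $X$, which limits the small values of $X$. Second, Jensen's inequality bounds $C$ from below by row averages of $\log X$, which limits the large values of $X$. The second fact excludes $1-t(X)>y_0$ (Section~\ref{sec:large}), and the first excludes $1-t(X)<y_0$ (Section~\ref{sec:small}). Both are needed at the corner of $\Phi$ (Section~\ref{sec:corner}). Section~\ref{sec:dense} transfers the inequality to $I_p$ and proves Theorem~\ref{thm:main}. Appendix~\ref{app:ldp} deduces the probabilistic statements.

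\medskip\noindent\textbf{Numerical input.} The proof evaluates elementary functions at finitely many stated points, and each evaluation can be repeated on a calculator. The inequalities in one variable are verified in Appendix~\ref{app:num}.

\section{Preliminaries}

\subsection{Spectral bounds}
Let $X$ be a density with $t(X)=1-y$, where $y=\ep^3\in(0,1)$. Let $T$ be its integral operator on $L^2[0,1]$, and let $C(\omega,\omega')=\int X(\omega,\cdot)X(\omega',\cdot)$ be the kernel of $T^2$. Put
\[
d=T1,\quad v=\iint(X-1)^2,\quad w=\|d\|^2-1,\quad \xi=Td-1-w,\quad u=\max\{\langle d,\xi\rangle,0\}.
\]
Note that $w\ge0$ and $\int\xi=0$. Since $X\ge0$, the largest eigenvalue $\rho=1+\Lambda\ge1$ of $T$ equals its norm. Let $\nu^3$ be the sum of the cubes of the other positive eigenvalues, and let $-l^3$ be the sum of the cubes of the negative ones. As $t(X)=\operatorname{tr}T^3$,
\[
l^3=y+z,\qquad\text{where }z=\rho^3-1+\nu^3 .
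\]
For $j=2,4$ let $E_j=\rho^j-1+\nu^j+l^j-\ep^j\ge0$.

\begin{lemma}\label{lem:spec}
\begin{enumerate}[label=(\alph*)]
\item $v\ge\ep^2+E_2$, $\ \iint C^2\le1+\ep^4+E_4$, and $E_2\ge2(\rho^2-1)$.
\item $\Lambda(1-\nu)\le w\le\rho^2-1$.
\item $\|\xi\|^2\le(1+w)(\rho^2-1-w)$ and $u\le\min\{\Lambda(1+w),\sqrt w\,\|\xi\|\}$.
\item If $v=\ep^2$, then $X(\omega,\omega')=1-\ep f(\omega)f(\omega')$ for a unit vector $f$ with $\int f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $1+v=\operatorname{tr}T^2$ and $\iint C^2=\operatorname{tr}T^4$. The first two claims follow by comparing the $\ell^2$, $\ell^3$ and $\ell^4$ norms of the negative eigenvalues, and of the positive ones other than $\rho$. Concavity of $s^{2/3}$ and $\ep\le1$ give $l^2-\ep^2\ge\rho^2-1$, hence the third claim.

For (b), $\|d\|\le\rho$ gives the upper bound. The lower bound is trivial if $\nu\ge1$. Otherwise $(\rho-T)(\nu-T)$ is positive semidefinite, and we test it on the constant $1$. Part (c) follows from $\|Td\|\le\rho\|d\|$, $\langle d,Td\rangle\le\rho\|d\|^2$ and $\langle d,\xi\rangle=\langle d-1,\xi\rangle$. In (d) we get $\rho=1$, $\nu=0$, $T1=1$, and exactly one negative eigenvalue.
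\end{proof}

\subsection{Functions of one variable}
Through Section~\ref{sec:corner} we write
\[
a=1-\ep,\quad b=1+\ep,\quad L=\artanh\ep=\phi'(\ep),\quad\lambda=L/\ep .
\]
Thus $\phi(\ep)=\ep L+\frac12\log ab$. Let $\Gamma$ be $h$ minus its chord through $a$ and $b$, so that $\iint\Gamma(X)=S(X)-\phi(\ep)$. Also $\iint(X-a)(X-b)=v-\ep^2$. Since $h''''>0$, the function $h$ lies above its cubic Hermite interpolant with double nodes $a$ and $b$. Explicitly, for $x\ge0$,
\begin{equation}\label{eq:herm}
\Gamma(x)\ge c_2(x-a)(x-b)+c_3(x-a)^2(b-x),\qquad c_2=\frac{b\lambda-1}{2\ep},\quad c_3=c_3(\ep)=\frac{\lambda-1}{2\ep^2}.
\end{equation}

The slopes of $3\Phi$ to the right and to the left of $y_0$ are
\[
\mu_0=\ep_0^{-2}\artanh\ep_0=1.877394\ldots,\qquad\mu_1=3\kappa=2.023415\ldots .
\]
The function $\phi(\ep)/\ep^3=\sum_{j\ge1}\ep^{2j-3}/(2j(2j-1))$ is convex, and its derivative at $\ep_0$ is negative because $\mu_0<\mu_1$. Therefore
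\begin{equation}\label{eq:Phiphi}
\Phi(\ep^3)\le\phi(\ep)\qquad(0\le\ep\le1).
\end{equation}

\section{The Euler--Lagrange equation of a counterexample}\label{sec:EL}

\subsection{Three cases}

\begin{proposition}\label{prop:EL}
Suppose that Theorem~\ref{thm:ineq} is false. Then there are a density $X$ with $y=1-t(X)\in(0,1)$ and $\Delta:=\Phi(y)-S(X)>0$, and numbers $\alpha,\mu$, such that
\begin{equation}\label{eq:EL}
\log X=\alpha-\mu C
\end{equation}
and one of the following holds:
\[
\textup{(A)}\ y>y_0,\ \mu=L/\ep^2;\qquad\textup{(B)}\ y=y_0,\ \mu_0\le\mu\le\mu_1;\qquad\textup{(C)}\ y<y_0,\ \mu=\mu_1 .
\]
\end{proposition}

\begin{proof}
Let $N\ge e^7$ bound some counterexample, and set $\Phi=0$ on $(-\infty,0)$. Minimize $S-\Phi(1-t)$ over densities bounded by $N$. Graphons are compact in the cut distance, $t$ and the integral are continuous, and $S$ is lower semicontinuous~\cite{Lov,CV}. So a minimizer $X$ exists. The minimum is negative, whence $y>0$. If $y=1$, then the support of $X$ has measure at most $1/2$ by Mantel's theorem, and Jensen's inequality gives $S(X)\ge\log2=\Phi(1)$. Hence $y<1$.

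Let $J$ be the set of values allowed for $\mu$ in the statement. Near $y$, the function $\Phi$ is smooth or is the minimum of two smooth functions. Move from $X$ towards another density $X'\le N$. By minimality and the convexity of $S$,
\[
S(X')-S(X)+\max_{\mu\in J}\ \mu\iint C(X'-X)\ge0 .
\]
So the convex set of pairs $(\iint C(X'-X),s)$ with $s\ge S(X')-S(X)$ misses the open convex cone $\{(r,s):s+\max_{\mu\in J}\mu r<0\}$. A separating line yields $\mu\in J$ such that $X$ minimizes the strictly convex functional $S(X')+\mu\iint CX'$. Hence $X=\min\{N,e^{\alpha-\mu C}\}$ for some $\alpha$.

Write $t=t(X)=\iint XC$. By Markov's inequality, the integral of $X$ over $\{C\le2t\}$ is at least $1/2$. As $x\log x\ge-1/e$ and $S(X)<\log2$, it follows that
\[
\min\{\log N,\alpha-2\mu t\}\le2(\log2+1/e)<2.2 .
\]
In case (A), $\mu t\le\frac32L/\sinh^2L<0.44$, and otherwise $\mu t\le\mu_1$. Thus $\alpha<7\le\log N$, which gives \eqref{eq:EL}.
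\end{proof}

Fix such an $X$ until the end of Section~\ref{sec:corner}, and write $S=S(X)$ and $\ell=\iint\log X$. Integrating \eqref{eq:EL} against $X$, against $1$, along a row, and after squaring, we find
\begin{gather}
\alpha=S+\mu(1-y),\qquad \ell=S-\mu(y+w),\qquad\int\log X(\omega,\cdot)=\ell-\mu\xi(\omega),\label{eq:mom1}\\
\iint\log^2X\le\ell^2+\mu^2\mathcal V,\qquad\text{where }\mathcal V=1+\ep^4+E_4-(1+w)^2 .\label{eq:mom2}
\end{gather}
The inequality uses Lemma~\ref{lem:spec}(a).

\subsection{Large values of $X$}
In cases (A) and (B) put
\[
\theta=\mu-\frac L{\ep^2},\qquad s_0=\frac{L}{\ep^2}\,ab+\theta(1-y),\qquad\zeta=\mu s_0,\qquad e_0=1.793\,\theta s_0 .
\]
In case (A) we have $\theta=0$ and $s_0=L/\sinh^2L<0.2884$. In case (B) we have $0\le\theta<0.1461$ and $s_0<0.321$.

\begin{lemma}\label{lem:jensen}
In cases (A) and (B) we have $X\le be^{s_0}$ and
\[
\iint(X-a)^2\big(b-\max\{X,1\}\big)\ge-2\ep b\,\mathcal B,
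\]
where $\mathcal B=\ep(e_0+2\zeta w)+2\zeta u+\frac b2(e_0+2\zeta w)^2+b\zeta^2\|\xi\|^2$.
\end{lemma}

\begin{proof}
Here $S=\phi(\ep)-\Delta$. With $s_1=s_0-\Delta$, \eqref{eq:mom1} gives
\[
\log(X/b)=s_1-\mu C,\qquad\ell=\tfrac12\log ab-\Delta-\theta y-\mu w .
\]
This proves the first claim. It also proves the second if $s_1\le0$, so assume $s_1>0$.

By Jensen's inequality and \eqref{eq:mom1},
\[
C(\omega,\omega')\ge\exp\big(2\ell-\mu\xi(\omega)-\mu\xi(\omega')\big).
\]
Since $s_0\le\frac12$, we have $s_1e^{2\Delta}\le s_0=\mu ab+\theta\ep^2a\le\mu ab\,e^{0.235\theta}$. As $2y_0+0.235<1.793$, we obtain $\mu C\ge s_1e^{-Z}$, where
\[
Z(\omega,\omega')=1.793\,\theta+2\mu w+\mu\xi(\omega)+\mu\xi(\omega').
\]
Thus $\log(X/b)\le s_1(1-e^{-Z})$. Solving for $Z$,
\[
s_1Z\ge\int_0^{\log(X/b)}\frac{ds}{1-s/s_1}\ge\chi(X/b),\qquad\chi(r)=-0.321\log\Big(1-\frac{\log r}{0.321}\Big),
\]
because the integral decreases when $s_1$ increases.

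We have $\chi(1)=0$ and $\chi'(1)=1$. With $s=0.321-\log r>0$, the function $\chi''(r)$ is a positive multiple of $e^{2s}(1-s)/s^2$, which decreases in $s$. So $\chi'''>0$, and $(\chi(r)-r+1)/(r-1)^2$ is increasing. Its value at $r=\frac12$ is $0.5229\ldots>\frac{12}{23}$.

Put $P=(X-a)/(b-a)$ and $Y=bs_1Z/(b-a)$, and note that $(b-a)/b\ge\frac{23}{24}$. Where $X\ge1$, the bound on $\chi$ gives $Y\ge(P-1)+\frac12(P-1)^2$, and therefore
\[
P+Y\ge\tfrac12\big(P^2+(2P-1)\big)\ge P\sqrt{2P-1}.
\]
Hence, everywhere,
\[
P^2\big(1-\max\{P,\tfrac12\}\big)+PY+\tfrac12Y^2=\tfrac12(P+Y)^2-P^2\max\{P-\tfrac12,0\}\ge0 .
\]
Multiplying by $(b-a)^3$ turns this into
\[
(X-a)^2\big(b-\max\{X,1\}\big)\ge-2\ep b\Big[(X-a)s_1Z+\frac b2s_1^2Z^2\Big].
\]
With $\bar Z=\iint Z\ge0$, we have $\iint(X-a)Z\le\ep\bar Z+2\mu u$ and $\iint Z^2=\bar Z^2+2\mu^2\|\xi\|^2$. Now use $s_1\le s_0$.
\end{proof}

\section{Large triangle deficits}\label{sec:large}

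\begin{proposition}\label{prop:A}
Case (A) does not occur.
\end{proposition}

\begin{proof}
Integrating \eqref{eq:herm} gives
\begin{equation}\label{eq:A}
c_2(v-\ep^2)<-c_3\iint(X-a)^2(b-X).
\end{equation}
Since $1/b<0.521$ and $0.35\lambda(\lambda-0.521)>\lambda-1$ for all real $\lambda$,
\[
\frac{2\ep bc_3}{c_2}=\frac{2(\lambda-1)}{\lambda-1/b}\le0.7\lambda .
\]
Here $\zeta=L^2\coth^2L/\sinh^2L$. The function $L^3/\sinh^2L$ decreases for $L\ge3/2$, so each of the following quantities is at most its value at $\ep_0$:
\[
\zeta\le0.5414,\qquad\lambda\zeta\le0.9351,\qquad\ep\lambda\zeta\le0.8603,\qquad b\zeta\le1.04 .
\]

\noindent\textbf{Step 1: a rough bound.} By Lemma~\ref{lem:jensen}, $X-b\le b(e^{s_0}-1)\le1.16\,bs_0$. So \eqref{eq:A} gives
\[
v-\ep^2\le0.406\,\zeta\,(v+\ep^2)\le0.22(v+\ep^2).
\]
By Lemma~\ref{lem:spec}(a), $r:=\rho^2-1\le\frac12(v-\ep^2)\le0.29$.

\noindent\textbf{Step 2: the contradiction.} As $b-X\ge b-\max\{X,1\}$, \eqref{eq:A} and Lemma~\ref{lem:jensen} give
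\[
2r\le v-\ep^2<0.7\lambda\mathcal B\le0.655\big[1.84w+2u+1.04(2w^2+\|\xi\|^2)\big].
\]
By Lemma~\ref{lem:spec}(c), $2u\le0.55w+1.82\|\xi\|^2$ and $\|\xi\|^2\le(1+w)(r-w)$. So the bracket is at most
\[
2.86r+w(2.86r-0.47-0.78w)\le2.86r+w(1.24r-0.78w)\le2.86r+0.5r^2\le3.01r .
\]
Thus $2r<1.98r$, which is impossible.
\end{proof}

\section{Small triangle deficits}\label{sec:small}

In this section we are in case (B) or (C). Then $S<\kappa y$ and $\mu\le\mu_1$, so \eqref{eq:mom1} gives
\begin{equation}\label{eq:cap}
X\le e^\alpha\le\exp(\mu_1-2\kappa y)\le2.646\,e^{2\kappa(y_0-y)} .
\end{equation}

\subsection{Two certificates}
The next two lemmas are proved in Appendix~\ref{app:num}.

\begin{lemma}\label{lem:var}
We have $v\le1.18$ and $v\le5\kappa y$.
\end{lemma}

\begin{lemma}\label{lem:cert}
Let $(g_1,g_2,c,c')$ be $(21.2,\,10,\,5.13,\,1.8)$ or $(14.05,\,8.5,\,3.05,\,1.1)$. For all $x>0$,
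\[
g_1h(x)-g_2(x-1-\log x)+\log^2x\ge\Big(c-c'\max\Big\{\log\frac x{2.646},0\Big\}\Big)(x-1)^2 .
\]
\end{lemma}

We call these the first and the second certificate. Integrate either one at $x=X$, using \eqref{eq:mom2} and \eqref{eq:cap}. The expression $g_1S+g_2\ell+\ell^2$ strictly increases with $S$, because $\ell\ge-\mu(y+w)\ge-5$. So we may replace $S$ by $\kappa y$. With $\ell_1=\kappa y-\mu(y+w)$, we get
\begin{equation}\label{eq:H}
0<g_1\kappa y+g_2\ell_1+\ell_1^2+\mu^2\mathcal V-\big(c-2\kappa c'(y_0-y)\big)v .
\end{equation}
For $\mu=\mu_1=3\kappa$, the right side divided by $\mu_1^2$ equals
\begin{equation}\label{eq:H1}
\frac{g_1-2g_2}{3\mu_1}y+\frac49y^2+\ep^4+E_4-\big(K-K'(y_0-y)\big)v-\Big(\frac{g_2}{\mu_1}+2-\frac43y\Big)w,
\end{equation}
where $K=c/\mu_1^2$ and $K'=2\kappa c'/\mu_1^2$. Also, Lemmas~\ref{lem:spec}(a) and~\ref{lem:var} give
\begin{equation}\label{eq:dom}
\rho^2-1+\nu^2+l^2\le1.18 .
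\end{equation}

\subsection{The range $\ep\le0.85$}

\begin{lemma}\label{lem:E}
$E_4-E_2\le(6.94-\frac43y)\Lambda(1-\nu)$.
\end{lemma}

\begin{proof}
Since $l\ge\nu$, \eqref{eq:dom} gives $\nu\le0.77$. It also gives
\[
l^3\le1.087\,l^2\le1.283-1.087(\rho^2-1+\nu^2).
\]
The function $s^6/3-s^4+s^2$ is increasing on $[0,\infty)$, so
\[
l^4-l^2-\ep^4+\ep^2\le\tfrac13(l^6-y^2)=\tfrac23zl^3-\tfrac13z^2 .
\]
Insert the bound on $l^3$ here and in $y=l^3-z$, and expand in $\Lambda$ and $\nu$. After dropping terms of favorable sign,
\begin{align*}
6.94-\tfrac43y&\ge5.22+6.89\Lambda+1.44\nu^2+1.33\nu^3,\\
E_4-E_2&\le4.57\Lambda+0.23\Lambda^2-\Lambda(2.17\nu^2+3.44\nu^3)-\nu^2\big(1-0.856\nu-\nu^2+0.724\nu^3+\tfrac13\nu^4\big).
\end{align*}
Subtract $\Lambda(1-\nu)$ times the first line from the second, and let $\nu\in[0,0.77]$.
\begin{itemize}
\item The coefficient of $\Lambda$ is at most $-0.65+5.22\nu-3.6\nu^2-2.3\nu^3$. This is at most $3.3\nu(1-\nu)$, because $1.92\nu-0.3\nu^2-2.3\nu^3\le0.6$.
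\item The coefficient of $\Lambda^2$ is $0.23-6.89(1-\nu)\le-5.8(1-\nu)$.
\item The last bracket is at least $\frac12(1-\nu)$, because $\nu^2-0.724\nu^3-\frac13\nu^4\le0.17$ and $0.356\nu\le0.28$.
\end{itemize}
So the difference is at most $(1-\nu)(3.3\Lambda\nu-5.8\Lambda^2-0.5\nu^2)\le0$.
\end{proof}

\begin{proposition}\label{prop:C1}
Case (C) does not occur with $\ep\le0.85$.
\end{proposition}

\begin{proof}
Use the first certificate. It has $K-K'(y_0-y)\ge0.79+0.593y$ and $g_2/\mu_1+2\ge6.94$. By Lemmas~\ref{lem:spec} and~\ref{lem:E}, positivity of \eqref{eq:H1} implies
\[
0<\ep^2f(\ep)+(0.21-0.593y)E_2,\qquad f(\ep)=0.198\ep+\ep^2-0.593\ep^3+\tfrac49\ep^4-0.79 .
\]
The function $f$ is increasing, with $f(0.85)<-0.03$ and $f(0.71)<-0.24$. For $\ep\ge0.71$ the second term is not positive. For $\ep\le0.71$, Lemma~\ref{lem:var} gives $E_2\le(3.38\ep-1)\ep^2$. The second term is then at most $0.22\ep^2$ if $\ep\le0.6$, and at most $0.12\ep^2$ if $0.6\le\ep\le0.71$. Each case is a contradiction.
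\end{proof}

\subsection{The range $0.85\le\ep\le\ep_0$}
The left side of \eqref{eq:dom} increases with $\Lambda$, $\nu$ and $y$. Setting $\nu=0$ or $\Lambda=0$ bounds the other variable. Then $z\le1.58(\rho^2-1+\nu^2)$ and \eqref{eq:dom} bound $z$. The result is, coordinatewise,
\begin{equation}\label{eq:box}
(\Lambda,\nu,z)\le(0.102,\,0.57,\,0.34)\ \text{ if }\ep\ge0.85,\qquad(\Lambda,\nu,z)\le(0.078,\,0.5,\,0.26)\ \text{ if }\ep=\ep_0 .
\end{equation}

\begin{lemma}\label{lem:table}
For each row below, the stated bounds imply $E_4-kE_2\le a_1\Lambda+a_2\Lambda^2-a_3\nu^2$.
\begin{center}
\begin{tabular}{cccccc}\toprule
Row&$k$&$(\Lambda,\nu,z)\le$&$a_1$&$a_2$&$a_3$\\\midrule
1&$1.25$&$(0.102,\,0.57,\,0.34)$&$2.463$&$11.19$&$0.613$\\
2&$0.744$&$(0.03,\,0.38,\,0.15)$&$4.575$&$11.08$&$0.303$\\
3&$1.625$&$(0.078,\,0.5,\,0.26)$&$0.898$&$10.25$&$1.248$\\
4&$1.587$&$(0.078,\,0.5,\,0.26)$&$1.056$&$10.31$&$1.198$\\\bottomrule
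\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
The function $\gamma(s)=\frac43s^{1/3}-\frac{2k}3s^{-1/3}$ is increasing and concave. Let $\gamma_0=\gamma(y_0)$ and $\gamma_1=\gamma'(y_0)$, both positive in every row. As $y\le y_0$,
\[
l^4-\ep^4-k(l^2-\ep^2)=\int_y^{y+z}\gamma\le\gamma_0z+\tfrac12\gamma_1z^2 .
\]
Expanding shows that the inequality holds with
\begin{gather*}
a_1=4-2k+3\gamma_0,\qquad a_3=k-\gamma_0\nu-\nu^2-\gamma_1\nu(z-\nu^3/2),\\
a_2=6+4\Lambda+\Lambda^2-k+\gamma_0(3+\Lambda)+\tfrac12\gamma_1(3+3\Lambda+\Lambda^2)^2 .
\end{gather*}
Replace $z$, then $\nu$ and $\Lambda$, by their upper bounds. This increases $a_2$ and decreases $a_3$.
\end{proof}

\begin{proposition}\label{prop:C2}
Case (C) does not occur with $\ep\ge0.85$. In case (B), if $\mu\ge2$, then $\Lambda<0.05$.
\end{proposition}

\begin{proof}
Let $A(y)=\frac{g_1-2g_2}{3\mu_1}y+\frac49y^2+y^{4/3}-Ky^{2/3}$. Then $A'$ is increasing. At $\ep=0.85$ it exceeds $0.89$ for the first certificate and $0.60$ for the second, while $1.18K'$ is below $0.70$ and $0.43$ respectively. Hence $A(y)+K'(y_0-y)v\le A(y_0)$. Evaluating the constants and using Lemma~\ref{lem:spec}, we find that \eqref{eq:H1} is at most
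\begin{align}
0.0793+E_4-1.25E_2-5.9\Lambda(1-\nu)&\quad\text{for the first certificate,}\label{eq:first}\\
-0.023+E_4-0.744E_2-5.16\Lambda(1-\nu)&\quad\text{for the second.}\label{eq:second}
\end{align}
In case (C) both numbers are positive. By row 1, \eqref{eq:first} is at most
\begin{equation}\label{eq:quad}
0.0793-3.437\Lambda+11.19\Lambda^2+5.9\Lambda\nu-0.613\nu^2\le0.0793-3.437\Lambda+25.39\Lambda^2 .
\end{equation}
The right side is convex and is negative at $0.03$ and at $0.102$, so $\Lambda<0.03$. The left side of \eqref{eq:quad} then gives $0.613\nu^2<0.088$. So $\nu<0.38$ and $z<0.15$. Now row 2 applies, and after maximizing over $\nu$ it bounds \eqref{eq:second} by
\[
-0.023-0.585\Lambda+33.05\Lambda^2 .
\]
This is negative on $[0,0.03]$, a contradiction.

In case (B), regard the right side of \eqref{eq:H} for the first certificate as a function of $\mu\in[2,\mu_1]$, with $w$, $v$ and $\mathcal V$ fixed. We have $\ell_1\le-1.03$ and $w\le0.163$, and $\mathcal V\ge\ep_0^4$ because $(1+w)^2\le\rho^4$. So its derivative is
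\[
-(10+2\ell_1)(y_0+w)+2\mu\mathcal V\ge-4.62 .
\]
Its value therefore exceeds its value at $\mu_1$ by at most $0.0265\mu_1^2$. By \eqref{eq:quad}, $0<0.106-3.437\Lambda+25.39\Lambda^2$. This fails on $[0.05,0.078]$, so $\Lambda<0.05$ by \eqref{eq:box}.
\end{proof}

\section{The corner}\label{sec:corner}

Only case (B) remains. Now $\ep=\ep_0$, $a=0.08$ and $b=1.92$. The certificate must vanish at both values of the two block density. Let $\ell_0=\frac12\log ab$ and
\[
G(x)=17.15\,\Gamma(x)-6.5(x-a)(x-b)+g\big(\log x-\ell_0-\lambda(x-1)\big)+(\log x-\ell_0)^2-L^2 .
\]
Then $G(a)=G(b)=0$. We choose $g=6.26476\ldots$ so that $G'(a)=0$. Put
\[
Q=-G'(b)/(b-a)^2=0.91035\ldots,\qquad\beta=2\ep_0bQ=3.21611\ldots .
\]
The following lemma is proved in Appendix~\ref{app:num}.

\begin{lemma}\label{lem:G}
For all $x>0$ we have $G(x)\ge Q(x-a)^2(b-\max\{x,1\})$.
\end{lemma}

\begin{proposition}\label{prop:B}
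Case (B) does not occur.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:G} and~\ref{lem:jensen} give $\iint G(X)+\beta\mathcal B\ge0$. By \eqref{eq:mom1}, $\ell_0-\ell=\Delta+\sigma$, where $\sigma=\theta y_0+\mu w<1$. The terms of $\iint G(X)$ that involve $\Delta$ add up to $\Delta(-17.15-g+2\sigma+\Delta)<0$. Hence \eqref{eq:mom2} gives
\[
0<-g\sigma+\sigma^2+\mu^2\mathcal V-L^2-6.5E_2+\beta\mathcal B .
\]
Using $L=\mu_0\ep_0^2$, write the right side as $\theta\mathcal M+\mathcal R$, where
\begin{align*}
\mathcal M&=-gy_0+2\mu_0\ep_0^4+1.793\beta\ep_0s_0+\theta\big(y_0^2+\ep_0^4+\tfrac b2\,1.793^2\beta s_0^2\big),\\
\mathcal R&=\mu^2E_4-6.5E_2-k_1w+k_2u+k_3(2w^2+\|\xi\|^2),
\end{align*}
and
\[
k_1=\mu(g-2y_0\theta)+2\mu^2-2\beta\zeta(\ep_0+be_0),\qquad k_2=2\beta\zeta,\qquad k_3=b\beta\zeta^2 .
\]
The quantity $\mathcal M$ increases with $\mu$ and is below $-0.14$ at $\mu_1$. So it suffices to show that $\mathcal R\le0$.

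Since $z\ge\frac32(\rho^2-1)$, we have $E_4\ge2(\rho^2-1)+\frac43\ep_0z\ge3.84w$. With $E_2,E_4,w,u,\xi$ fixed, it follows that
\[
\partial_\mu\mathcal R\ge2\mu(E_4-2w)-gw\ge0 .
\]
We may therefore evaluate $\mathcal R$ at $\mu=2$ if $\mu\le2$, and at $\mu_1$ otherwise. At these two points we may replace $(k_1,k_2,k_3)$ by $(15.87,\,4.06,\,2.46)$ and by $(15.89,\,4.18,\,2.6)$ respectively, since this increases $\mathcal R$.

By Lemma~\ref{lem:spec}(c), the last three terms of $\mathcal R$ add up to at most
\[
k_2\Lambda+k_3(\rho^2-1)-w\big(k_1+k_3-k_2\Lambda-k_3(\rho^2-1)-k_3w\big).
\]
This decreases in $w$ on $[0,\rho^2-1]$, so we may put $w=\Lambda(1-\nu)$. Since $\Lambda\le0.078$, the result is at most
\[
(k_2+k_3-k_1)\Lambda+(k_2+4.078k_3)\Lambda^2+(k_1+k_3)\Lambda\nu .
\]
Bound $\mu^2E_4-6.5E_2$ by row 3 or row 4 of Lemma~\ref{lem:table}, and maximize over $\nu$. This gives
\[
\mathcal R\le-5.75\Lambda+72\Lambda^2\quad\text{if }\mu\le2,\qquad\mathcal R\le-4.78\Lambda+74.5\Lambda^2\quad\text{if }\mu>2 .
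\]
In the first case $\Lambda\le0.078$ by \eqref{eq:box}. In the second case $\Lambda<0.05$ by Proposition~\ref{prop:C2}. Either way $\mathcal R\le0$.
\end{proof}

Propositions~\ref{prop:A}, \ref{prop:C1}, \ref{prop:C2} and~\ref{prop:B} exclude every case of Proposition~\ref{prop:EL}. This proves Theorem~\ref{thm:ineq}.

\section{Minimizers of the dense problem}\label{sec:dense}

\subsection{From $h$ to $i_p$}

\begin{proposition}\label{prop:transfer}
Let $p\in(0,1)$. Let $W$ be a graphon with edge density $m\in(0,1/2]$ and $t(W)=m^3(1-\ep^3)$, where $0<\ep<1$. Let $B=B_{m(1-\ep),m(1+\ep)}$. Then
\[
I_p(W)\ge I_p(B)-m\big(\phi(\ep)-\Phi(\ep^3)\big).
\]
If $\ep\ge\ep_0$ and $I_p(W)=I_p(B)$, then $W$ is a relabeling of $B$.
\end{proposition}

\begin{proof}
Let $X=W/m$, $\varrho=m/(1-m)\le1$ and $\tilde h(x)=\varrho^{-1}h(1-\varrho(x-1))$. Then $i_p(mx)$ differs from $m(h(x)+\tilde h(x))$ by an affine function.

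At the double nodes $1\pm\ep$, the Hermite interpolants of $h$ and $\tilde h$ have cubic coefficients $-c_3(\ep)$ and $\varrho^2c_3(\varrho\ep)$. As $c_3$ is increasing, $\vartheta=\varrho^2c_3(\varrho\ep)/c_3(\ep)$ lies in $(0,1]$. The interpolant of $f=\vartheta h+\tilde h$ is thus a quadratic, with positive leading coefficient because $f$ is strictly convex. Since $f''''>0$, this quadratic lies below $f$ on $[0,1/m]$ and touches it only at $1\pm\ep$. Now $v\ge\ep^2$ gives
\[
D_f:=\iint f(X)-\tfrac12\big(f(1-\ep)+f(1+\ep)\big)\ge0 .
\]
Moreover
\[
I_p(W)-I_p(B)=m\big[D_f+(1-\vartheta)(S(X)-\phi(\ep))\big].
\]
Theorem~\ref{thm:ineq} and \eqref{eq:Phiphi} give the inequality.

If $\ep\ge\ep_0$ and $I_p(W)=I_p(B)$, then $D_f=0$. So $v=\ep^2$ and $X$ takes only the values $1\pm\ep$. Lemma~\ref{lem:spec}(d) then shows that $W$ is a relabeling of $B$.
\end{proof}

Corollary~\ref{cor:et} is the case $p=1/2$, $\ep\ge\ep_0$ of this proposition.

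\subsection{Reduction to two blocks}
Let $0<q<p\le1/2$. A minimizer $W$ of \eqref{eq:V} exists by compactness. It satisfies $W\le p$, since otherwise truncation at $p$ lowers the cost. It satisfies $t(W)=q^3$, since otherwise a small step towards the constant $p$ lowers the cost. If $W$ is not constant, then Jensen's inequality and $I_p(W)\le i_p(q)$ show that its edge density $m$ exceeds $q$.

For $M\ge1$ define $\ep$ by $1-\ep^3=M^{-3}$, and put
\[
x_\pm=M(1\pm\ep)=M\pm(M^3-1)^{1/3},\qquad F(M)=\tfrac12\big(i_p(qx_-)+i_p(qx_+)\big)\quad\text{when }qx_+\le1 .
\]
Thus $F(M)$ is the cost of the two block graphon with edge density $qM$ and triangle density $q^3$. Derivatives below are in $M$. We have
\[
x_\pm'=1\pm\ep^{-2},\qquad x_+''=-x_-''=-\frac{2(1-\ep^3)}{M\ep^5}.
\]
Up to an affine function, $F/q$ equals $M\log M+M\phi(\ep)+R(M)$, where
\[
R=\frac1{2q}\sum_\pm(1-qx_\pm)\log(1-qx_\pm)=-M+\sum_{j\ge2}\frac{q^{j-1}}{j(j-1)}P_j,\qquad P_j=\frac{x_+^j+x_-^j}2 .
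\]
Let $M_1=1.65322\ldots$ correspond to $\ep=\ep_0$.

\begin{lemma}\label{lem:convex}
Each $P_j$ is convex for $\ep\ge0.85$, and $F$ is strictly convex for $M\ge M_1$.
\end{lemma}

\begin{proof}
We have $P_j''\ge\frac j2x_+^{j-2}(x_+'^2+x_+x_+'')$. For $\ep\ge0.85$, $x_+'^2\ge4$ and $-x_+x_+''=2(1+\ep)(1-\ep^3)\ep^{-5}<3.3$. This proves the first claim, so $R$ is convex there.

Next, $M\log M+M\phi(\ep)=\frac12\sum_\pm x_\pm\log x_\pm$. With $L=\artanh\ep$, its second derivative is at least
\[
\frac{x_+'^2}{2x_+}+x_+''L\ge\frac1{M\ep^3}\Big(\ep-\frac{2(1-\ep^3)L}{\ep^2}\Big).
\]
This is positive for $\ep\ge\ep_0$, because $(1-\ep^3)L\ep^{-2}<0.44$.
\end{proof}

\begin{proposition}\label{prop:two}
Let $q\le0.13$. Every nonconstant minimizer is a relabeling of $B_{qx_-,qx_+}$ for some $M\ge M_1$, and at most one value of $M$ arises.
\end{proposition}

\begin{proof}
Let $W$ be a nonconstant minimizer, with edge density $qM$. If $M\ge M_1$, then Proposition~\ref{prop:transfer} identifies $W$, and Lemma~\ref{lem:convex} gives uniqueness. It remains to exclude $1<M<M_1$.

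On $[1,M_1]$, the lower bound in Proposition~\ref{prop:transfer} is $q\mathcal L(M)$ plus an affine function, where
\[
\mathcal L(M)=M\log M-\kappa M^{-2}+R(M).
\]
At $1$ and at $M_1$ this bound equals $F$, the cost of a feasible graphon. So it suffices to show that $\mathcal L$ plus an affine function cannot attain its minimum over $[1,M_1]$ at an interior point. Write $\mathcal Df(M)=f(M)-f(1)-(M-1)f'(M)$. At such a point we would have $\mathcal L''\ge0$ and $\mathcal D\mathcal L\le0$.

\noindent\textbf{Step 1: $\mathcal L''<0$ for $\ep\le0.85$.} Here $\varrho=qM/(1-qM)\le0.218$. Direct differentiation and $\artanh s\ge s$ give
\[
MR''\le\varrho\Big[\frac{1+\ep^{-4}+2\varrho/\ep}{1-\varrho^2\ep^2}-\frac{2(1-\ep^3)}{\ep^4}\Big]\le\varrho\Big[1.036+\frac{2.452}\ep-\frac{0.964}{\ep^4}\Big].
\]
The last bracket increases with $\ep$, so it is at most $2.08$. Hence
\[
M\mathcal L''=1-6\kappa(1-\ep^3)+MR''\le-0.56+0.46<0 .
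\]

\noindent\textbf{Step 2: $\mathcal D\mathcal L>0$ for $0.85\le\ep\le\ep_0$.} The first two terms of $\mathcal L$ contribute
\[
\log M-M+1+\kappa(1-3M^{-2}+2M^{-3}).
\]
Its derivative is $(M-1)(6\kappa-M^3)M^{-4}$, so its minimum on this range is at an endpoint. The endpoint values are $0.0663\ldots$ and $0.0821\ldots$.

By Lemma~\ref{lem:convex}, $\mathcal DR$ decreases on this range, so it is at least $\mathcal DR(M_1)$. Each $\mathcal DP_j(M_1)$ is negative. For $j\ge3$ this follows from $P_j'\ge jP_j/M$, and for $j=2$ the value is $-0.46\ldots$. So $\mathcal DR(M_1)$ is smallest at $q=0.13$, where the closed formula for $R$ gives $-0.0605\ldots$. Thus $\mathcal D\mathcal L>0.005$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\noindent\textbf{Step 1: a single threshold.} Let $W$ be nonconstant, with $t(W)\le q^3$ and $I_p(W)\le i_p(q)$. As above, its edge density $m$ exceeds $q$. For $0<s<1$, the function $f(x)=i_p(sx)-si_p(x)$ has derivative $s\log\frac{s(1-x)}{1-sx}$, so it is concave and strictly decreasing. Hence
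\[
I_p(sW)=sI_p(W)+\iint f(W)\le si_p(q)+f(m)<i_p(sq),
\]
and therefore $V_p(sq)<i_p(sq)$.

Let $q_c=\sup\{q\in(0,p):V_p(q)<i_p(q)\}$. This is positive, because $B_{0,p}$ has no triangles and costs $i_p(0)/2$. By the previous paragraph, the constant is the unique minimizer for $q>q_c$ and is not a minimizer for $q<q_c$.

\noindent\textbf{Step 2: $q_c\le0.13$.} We may assume $p>0.13$. Take $q=0.13$, and suppose that there is a nonconstant minimizer. By Proposition~\ref{prop:two} it costs $F(M)$ for some $M\ge M_1$. Since $qx_+\le p\le\frac12$, we have $q(M-M_1)\le0.046$. The difference $F(M)-F(1)$ is smallest when $p=1/2$. For that value of $p$,
\[
F(M_1)-F(1)=0.0040\ldots,\qquad F'(M_1)/q=-0.0179\ldots .
\]
By convexity, $F(M)-F(1)\ge0.004-0.018\cdot0.046>0$, a contradiction.

\noindent\textbf{Step 3: conclusion.} For $q<q_c$, Proposition~\ref{prop:two} shows that the minimizers are the relabelings of a single graphon $B_{a_q,b_q}$. The bound $\ep\ge\ep_0$ means that $a_q\le b_q/24$. It also gives $qM_1\le p$, so $q_c<p$.

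At $q_c$ the constant is a minimizer, since a strictly better graphon would remain strictly better at slightly larger $q$. A limit point of $(a_q,b_q)$ as $q\uparrow q_c$ gives a feasible nonconstant graphon at $q_c$ of cost at most $i_p(q_c)$. By Proposition~\ref{prop:two}, its relabelings are the only nonconstant minimizers.

We have shown that $V_p=\Vs$ on $(0,p)$. Hence $q_c=q_*$, and for $q\le q_*$ the pair $(a_q,b_q)$ is the only one with $a<b$ that attains \eqref{eq:Vs}. \qed

\section{Open problems}

\noindent\textbf{Larger $p$.} Our theorems do not cover $p>1/2$. Numerically, the two block graphon that ties with the constant at $p=0.9$ has $\ep\approx0.84$, outside the sharp range of Theorem~\ref{thm:ineq}. What is the largest $p$ for which Theorem~\ref{thm:main} holds?

\medskip\noindent\textbf{The range of the sharp inequality.} The value $0.92$ comes from the method. What is the least $\ep_1$ such that $S(X)\ge\phi(\ep)$ for every density with $t(X)=1-\ep^3$ and $\ep\ge\ep_1$?

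\appendix
\section{From the variational problem to the random graph}\label{app:ldp}

We use the theorem of Chatterjee and Varadhan~\cite[Theorem~2.3]{CV}. For fixed $p$, it states that $W_n$ satisfies a large deviation principle on the compact space of graphons modulo $\delta_\square$, with speed $n^2/2$ and lower semicontinuous rate function $I_p$.

\begin{proof}[Proof of Theorems~\ref{thm:rate} and~\ref{thm:structure}]
The event $T_n\le\eta\E[T_n]$ is the event $t(W_n)\le q^3(1-\frac1n)(1-\frac2n)$. It is contained in the closed set $\{t\le q^3\}$. For $q'<q$ and large $n$, it contains the open set $\{t<q'^3\}$.

If $W$ is a minimizer and $s<1$, then $sW$ lies in one of these open sets, and $I_p(sW)\to I_p(W)$ as $s\uparrow1$. So the event has probability $\exp(-(V_p(q)+o(1))n^2/2)$. Theorem~\ref{thm:main} now gives Theorem~\ref{thm:rate}.

The graphons with $t\le q^3$ at distance at least $\delta$ from every minimizer form a compact set. The minimum of $I_p$ on it exceeds $V_p(q)$. The large deviation upper bound for this set, together with Theorem~\ref{thm:main}, gives Theorem~\ref{thm:structure}.
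\end{proof}

\section{Inequalities in one variable}\label{app:num}

\subsection{Proof of Lemma~\ref{lem:var}}
The function $h(x)/(x-1)^2$ is decreasing, and it exceeds $1/5$ at $7.57>e^{\mu_1}$. By \eqref{eq:cap}, $v\le5S\le5\kappa y$.

Let $Y=3\exp(\mu_1-2\kappa y)\ge7.9$, so that $3X\le Y$. We have
\[
\iint h(3X)=3S+3\log3-2\le\tfrac32(3.986-\log Y).
\]
The same monotonicity gives
\[
9v+4=\iint(3X-1)^2\le\frac32\cdot\frac{(3.986-\log Y)(Y-1)^2}{h(Y)} .
\]
Let $f(Y)=9.74h(Y)-(3.986-\log Y)(Y-1)^2$. On $[7.9,\infty)$,
\[
f''(Y)=2\log Y-4.972+7.74/Y-Y^{-2}\ge0.12 .
\]
Since $f(9.3)>0.18$ and $|f'(9.3)|<0.03$, we get $f>0$ there. Hence $9v+4\le14.61$, and $v\le1.18$. \qed

\subsection{A test for nonnegativity}\label{app:test}
Let $f$ be a linear combination of $1$, $x$, $x^2$, $\log x$, $x\log x$ and $\log^2x$, with a positive coefficient of $\log^2x$ and a nonzero coefficient of $x^2$. As a function of $s=\log x$, its third derivative has the form $e^s(A_0+A_1s+A_2e^s)$ and so has at most two zeros. By Rolle's theorem $f$ has at most four critical points, hence at most two local minima. Also $f\to\infty$ as $x\to0$. Consequently, if $f$ has two local minima with nonnegative values and $f(x_1)\ge0$, then $f\ge0$ on $(0,x_1]$.

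We locate a local minimum using three points at spacing $\delta$ whose middle value $f_0$ is the smallest. If $f''\le D$ between them, the value at this minimum is at least $f_0-D\delta^2/2$. Values listed below are rounded.

\subsection{Proof of Lemma~\ref{lem:cert}}
Let
\[
f(x)=g_1h(x)-g_2(x-1-\log x)+\log^2x-c(x-1)^2 .
\]
It has a local minimum with value $0$ at $x=1$, because $f''(1)=g_1-g_2+2-2c>0$. For $s\ge3$, the second derivative of $s\mapsto f(e^{-s})$ is
\[
2-e^{-s}(g_1s-g_1+g_2-2c)-4ce^{-2s}\le2 .
\]
The following values give a second local minimum, with positive value.
\begin{center}
\begin{tabular}{lcc}\toprule
Certificate&$s$&$f(e^{-s})$\\\midrule
first&$4.35,\ 4.45,\ 4.55$&$0.0311,\ 0.0255,\ 0.0313$\\
second&$3.3,\ 3.4,\ 3.5$&$0.0190,\ 0.0134,\ 0.0155$\\\bottomrule
\end{tabular}
\end{center}
Let $x_1=2.646$ and $\tilde f(x)=f(x)+c'(x-1)^2\log(x/x_1)$. At $x_1$, the triple $(\tilde f,\tilde f',\tilde f'')$ equals $(0.0067,\,0.099,\,0.114)$ for the first certificate and $(0.0114,\,0.205,\,0.315)$ for the second. In particular $f(x_1)>0$, so $f\ge0$ on $(0,x_1]$ by Section~\ref{app:test}. Finally,
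\[
x^3\tilde f'''(x)=2c'(x^2+x+1)-g_1x+2g_2-6+4\log x .
\]
This equals $0.127$ and $1.14$ respectively at $x_1$, and it increases on $[x_1,\infty)$. Hence $\tilde f\ge0$ there. \qed

\subsection{Proof of Lemma~\ref{lem:G}}
First let $f(x)=G(x)-Q(x-a)^2(b-x)$. Then $x^4f''''(x)$ equals $34.3x-12\log x$ plus a constant, which is strictly convex. So $f$ has at most six zeros, counted with multiplicity. It has double zeros at $a$ and $b$. Moreover $f\to\infty$ as $x\to0$, $f(1/2)=-0.053$ and $f(1)=0.0061$. The sign changes in $(0,1/2)$ and $(1/2,1)$ account for the other two zeros. Hence $f\ge0$ on $[1,\infty)$.

Next let $f(x)=G(x)-0.8376(x-a)^2$, and note that $0.8376>Q(b-1)$. We have
\[
x^2f''(x)=17.15x-14.6752x^2-(g-2-2\ell_0)-2\log x .
\]
This is positive at $a$, so $f$ has a local minimum with value $0$ there. On $[0.28,0.38]$ the right side is increasing and at most $0.2$, so $f''\le3$ on that interval. The values of $f$ at $0.28$, $0.33$ and $0.38$ are $0.0118$, $0.0100$ and $0.0112$. So the second local minimum is positive. Since $f(1)=0.0060$, Section~\ref{app:test} gives $f\ge0$ on $(0,1]$. \qed

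\end{document}
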